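\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\ball}{\mathbb B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf Asymptotic states for the Maxwell-Schr\"odinger system with arbitrarily large initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the large time behaviour of solutions of the Maxwell-Schr\"odinger system with localized initial data of any size and with no symmetry. Every such solution has an asymptotic state inside the light cone, and the charge which fails to scatter there is bounded in terms of the current outside the cone. If the Schr\"odinger function decays at the free rate outside the cone, modified scattering holds in the whole space. Without any such assumption, as the speed of light tends to infinity, the charge which fails to scatter tends to zero and the charge density converges to that of the Hartree equation, uniformly for all times. We also prove that every finite energy solution disperses outside a set of times of finite logarithmic measure.
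\end{abstract}

\noindent MS Classification: Primary 35P25. Secondary 35B40, 35Q40, 35Q61.

\noindent Key words: Long range scattering, asymptotic completeness, nonrelativistic limit, Maxwell-Schr\"odinger system.

\section{Introduction}

This paper deals with the problem of asymptotic completeness for the Maxwell-Schr\"odinger system (MS) in $\R^{3+1}$, which couples a nonrelativistic charged wave function to its own electromagnetic field. In the Coulomb gauge $\nabla\cdot A=0$ the equations are
\begin{equation}\label{MS}
\left\{\begin{array}{l}
i\partial_tu=-\frac12\Delta_Au+g(u)u,\\[4pt]
(\partial_t^2-c^2\Delta)A=Pj .
\end{array}\right.
\end{equation}
Here $\nabla_A=\nabla-iA$, $\Delta_A=\nabla_A^2$, $P=1-\nabla\Delta^{-1}\nabla\cdot$, and
\[
\rho=|u|^2,\qquad j=\Im\bar u\nabla_Au,\qquad g(u)=(4\pi|x|)^{-1}\star\rho .
\]
The speed of light $c$ equals $1$ unless otherwise stated. By $c=\infty$ we mean the Hartree equation, obtained by setting $A=0$ in the first line.

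The Cauchy problem for \eqref{MS} is globally well posed \cite{NW,BT}. We use Theorem 1 of \cite{BT}: data $(u,A,\partial_tA)(0)$ in $H^2\times H^2\times H^1$ generate a unique global solution, continuous in that space; data in $H^1\times H^1\times L^2$ generate a global solution which is the unique strong limit of the previous ones. We call the latter \emph{finite energy solutions}. With $W=(\partial_tA,c\nabla A)$, they conserve the charge and the energy
\[
Q=\|u\|_2^2,\qquad H=\tfrac12\big(\|\nabla_Au\|_2^2+\|W\|_2^2+\|\nabla g(u)\|_2^2\big).
\]

The interaction in \eqref{MS} is of long range, so that the asymptotic form of $u$ contains a logarithmic phase. Scattering theory for MS has concentrated on the modified wave operators, that is on solutions with prescribed behaviour at infinity. They were constructed for small asymptotic data by Tsutsumi \cite{T} and Shimomura \cite{Sh}, and for large ones by Ginibre and Velo \cite{GV1,GV2}, who also proved uniqueness \cite{GV3}. See \cite{LW} for the Lorenz gauge. Asymptotic completeness is the converse question: does a solution with given initial data behave in that way? For the Maxwell-Dirac system there is a small data theory, see \cite{HIS} and its references. For the Hartree equation with large data, Hirata \cite{Hi} obtained asymptotic states as weak limits, and Xie \cite{X} recently proved modified scattering in $L^2$. We know of no result on the asymptotics, or even on the decay, of general large solutions of MS.

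There is a structural difficulty. The Schr\"odinger equation allows all velocities. For two charges moving side by side faster than light, the magnetic attraction exceeds the electric repulsion, and such charges also emit Cherenkov radiation. Thus MS ceases to be repulsive in the region $|x|>ct$, where it has no physical meaning anyway. We shall prove that completeness can fail only because of that region, and that the failure disappears in the limit $c\to\infty$.

We call a solution \emph{localized} if its data belong to $H^2\times H^2\times H^1$ and
\[
|x|^2u(0)\in L^2,\qquad |x|W(0)\in L^2 .
\]
We write $y=x/t$ and $\la y\ra=(1+|y|^2)^{1/2}$, and we denote by $\ball$ the ball $|y|<1$. For $t>0$ we define the profile $v$ and the rescaled current $J$ by
\begin{equation}\label{profile}
u(t,x)=(it)^{-3/2}e^{ix^2/2t}v(t,x/t),\qquad j(t,x)=t^{-3}J(t,x/t).
\end{equation}
For a free solution, $v(t)$ tends to a limit $w_+$ and $J(t)$ tends to $y|w_+|^2$. We measure the deviation from that behaviour \emph{outside} the light cone by
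\begin{equation}\label{gamma}
\gamma=\inf_{\mu\in C_0^\infty(\R^3,\R)}\ \liminf_{T\to\infty}\ \frac1{\ln T}\int_1^T\frac{dt}t\int_{|y|>1}|y|^2\,|J(t,y)-y\mu(y)|^2\,dy\ \in[0,\infty].
\end{equation}

\begin{proposition}\label{P1}
Let $(u,A)$ be any localized solution.

(1) There exist a smooth real phase $\varphi_L(t,\cdot)$ on $\ball$, given by \eqref{phiL} below, a function $w_+\in L^2(\ball)$ and a positive measure $\nu$ on $\ball$ such that, as $t\to\infty$,
\[
e^{i\varphi_L(t)}v(t)\rightharpoonup w_+\ \text{ weakly in }L^2(\ball),\qquad |v(t)|^2dy\to\nu\ \text{ in }\mathcal D'(\ball).
\]

(2) The measure $\nu-|w_+|^2dy$ is positive and
\begin{equation}\label{defect}
\nu(\ball)-\|w_+\|_2^2\le80\,\gamma .
\end{equation}
In particular, if $\gamma=0$, then $e^{i\varphi_L(t)}v(t)\to w_+$ strongly in $L^2_{loc}(\ball)$.
\end{proposition}

The left hand side of \eqref{defect} is the charge which has asymptotic speed less than one and does not scatter. One has $\gamma=0$ as soon as $J(t)$ converges in $L^2(|y|>1,|y|^2dy)$ to a field of the form $y\mu(y)$, at no specified rate. The next result needs only an upper bound outside the cone, and it describes the whole solution.

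\begin{proposition}\label{P2}
Let $(u,A)$ be a localized solution such that, for some constant $C$,
\begin{equation}\label{ext}
|u(t,x)|\le C\,t^{-3/2}\la x/t\ra^{-3}\qquad\text{for }|x|\ge t\ge1 .
\end{equation}
Then $\|u(t)\|_6=O(t^{-1/2})$ and the following holds.

(1) There exists $w_+\in L^2(\R^3)$ with $\|w_+\|_2^2=Q$ such that
\begin{equation}\label{AC}
\lim_{t\to\infty}\Big\|u(t,x)-(it)^{-3/2}\exp\Big(\frac{ix^2}{2t}-i(\ln t)V_+(x/t)\Big)w_+(x/t)\Big\|_2=0 .
\end{equation}
Here $V_+=g(w_+)-y\cdot a_+$ belongs to $L^2_{loc}$, and $a_+$ is defined by
\begin{equation}\label{aplus}
\hat a_+(\xi)=\int_0^1\frac{\sin((1-s)|\xi|)}{|\xi|}\,\widehat{PJ_+}(s\xi)\,ds,\qquad J_+=y|w_+|^2 .
\end{equation}

(2) There exists a divergence free solution $A_0$ of the free wave equation, of finite energy, such that $\nabla_{t,x}(A-A_0)(t)\to0$ in $H^{-\varepsilon}$ for every $\varepsilon>0$.
\end{proposition}

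The construction of $\varphi_L$ and $w_+$ in Proposition \ref{P1} applies for every $c\ge1$, in the ball $|y|<c$. We denote the resulting functions, extended by zero, by $\varphi_c$ and $w_c$. The last two results make no assumption on the behaviour of the solution.

\begin{proposition}\label{P3}
Let $u_0\in H^2$ with $|x|^2u_0\in L^2$. For $c\ge1$ let $(u_c,A_c)$ be a localized solution with $u_c(0)=u_0$, and let $\la x\ra W_c(0)$ be bounded in $L^2$ uniformly in $c$. Let $v_c$ be the profile of $u_c$ and let $u_\infty$ solve the Hartree equation with data $u_0$. Then
\begin{gather}
\lim_{c\to\infty}\ \limsup_{t\to\infty}\ \|v_c(t)-e^{-i\varphi_c(t)}w_c\|_2=0,\label{NR1}\\
\lim_{c\to\infty}\ \sup_{t\in\R}\ \big\|\,|u_c(t)|-|u_\infty(t)|\,\big\|_2=0 .\label{NR2}
\end{gather}
\end{proposition}

\begin{proposition}\label{P4}
For every finite energy solution and every $\varepsilon>0$, the set of $t\ge1$ where $\|u(t)\|_4>\varepsilon$ has finite measure with respect to $dt/t$.
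\end{proposition}

\begin{remark}
We do not prove completeness at fixed $c$ for all data. We do not know whether \eqref{ext}, or $\gamma=0$, holds for all smooth rapidly decreasing data, and the attraction mentioned above is a reason for doubt. The convergence \eqref{AC} holds in $L^2$, as in \cite{X}, and not in the weighted spaces of \cite{GV2,GV3}.
\end{remark}

\begin{remark}
The function $t^{-1}a_+(x/t)$ is the retarded potential of the asymptotic current. The wave operators of \cite{GV2} are built on the advanced one. For the role of the retarded interaction in the Maxwell-Dirac system, see \cite{CL}.
\end{remark}

\begin{remark}
The nonrelativistic limits for large data that we know of, such as \cite{BMS} for the Maxwell-Klein-Gordon system, hold on bounded time intervals. The point of \eqref{NR2} is the supremum over all times.
\end{remark}

\begin{remark}
Proposition \ref{P4} excludes standing waves, breathers and travelling waves of any speed with $u\neq0$. Travelling waves do exist if the term $g(u)u$ is omitted \cite{PS}.
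\end{remark}

The proofs rest on two new estimates. The first one (Proposition \ref{main}) comes from a dilation identity. Although MS has neither Galilei nor Lorentz invariance, the pseudoconformal law of the Hartree equation \cite{GV0} extends to it, and the only term of the wrong sign is a magnetic energy located in $|x|>t$. That term is expected to grow like $\ln t$ even for dispersive solutions. We remove the growth by subtracting the field of freely moving charges. The second estimate (Lemma \ref{persist}) holds for every localized solution, uniformly in $c$. It shows that a subluminal part of $v$ which is not too large and not too oscillating at one late time scatters, whatever the rest of the solution does. We connect the two by an entropy bound and an amplitude truncation. Those two devices were used for the Hartree equation by Xie \cite{X}. The idea of testing a solution against its value at an earlier time goes back to \cite{TY}.

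Section 2 contains the equation for the profile and the local conservation laws, and Section 3 some elementary lemmas. In Section 4 we derive the a priori estimates and prove Proposition \ref{P4}. Propositions \ref{P1} and \ref{P3} are proved in Section 5, and Proposition \ref{P2} in Section 6.

\section{The auxiliary system}

Together with \eqref{profile} we set $a(t,y)=tA(t,ty)$ and $n=|v|^2$. Norms of $v,a,n,J$ are taken in the variable $y$, and norms of $u,A,\rho,j$ in the variable $x$. The Schr\"odinger equation and the conservation of charge become
\begin{gather}
i\partial_tv=-(2t^2)^{-1}\Delta_av+t^{-1}Vv,\qquad V=g(v)-y\cdot a,\label{veq}\\
t\partial_tn+\nabla\cdot\tilde J=0,\qquad\tilde J=J-yn=t^{-1}\Im\bar v\nabla_av .\label{cont}
\end{gather}
If $\varphi$ is a real phase, $w=e^{i\varphi}v$ and $b=a+\nabla\varphi$, then
\begin{equation}\label{weq}
i\partial_tw=-(2t^2)^{-1}\Delta_bw+(t^{-1}V-\partial_t\varphi)w .
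\end{equation}
We shall make two different choices of $\varphi$, in Sections 5 and 6. The basic quantities to be estimated are
\begin{equation}\label{kS}
k(t)=\|\nabla_{A+y}u(t)\|_2=t^{-1}\|\nabla_av(t)\|_2,\qquad S(T)=\int_1^Tk(t)^2\,dt .
\end{equation}
We write $\tilde j=j-y\rho=\Im\bar u\nabla_{A+y}u$. Since $|\nabla|u||\le|\nabla_{A+y}u|$, we have
\begin{equation}\label{dia}
\|\tilde j\|_1+\|\nabla\rho\|_1\le3Q^{1/2}k,\qquad\|u\|_6\le Ck .
\end{equation}

Let now $c=1$. The fields $E=-\partial_tA-\nabla g(u)$ and $B=\nabla\times A$ satisfy the Maxwell equations with sources $(\rho,j)$. We set
\[
e=\tfrac12(|E|^2+|B|^2),\quad\Pi=E\times B,\quad\Sigma_{lm}=e\delta_{lm}-E_lE_m-B_lB_m,\quad F=E+y\times B .
\]
Thus $\Sigma$ has trace $e$, and $F$ is the force on a unit charge of velocity $y$. With summation over repeated indices, the usual balance laws for $H^2$ solutions read
\begin{gather}
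\partial_te+\nabla\cdot\Pi=-j\cdot E,\qquad\partial_t\Pi_l+\partial_m\Sigma_{lm}=-(\rho E+j\times B)_l,\label{field}\\
\begin{gathered}
\partial_t\|\nabla_Au\|_2^2=2\int j\cdot E,\\
\partial_tj_l+\partial_m\big(\Re\overline{(\nabla_Au)_l}(\nabla_Au)_m-\tfrac14\partial_l\partial_m\rho\big)=(\rho E+j\times B)_l .
\end{gathered}\label{matter}
\end{gather}
The relations \eqref{field} hold for any solution of the Maxwell equations, with its own sources.

\section{Notation and preliminary estimates}

We denote by $\|\cdot\|_r$ the norm of $L^r(\R^3)$ and by $\la\cdot,\cdot\ra$ the scalar product of $L^2$, linear in the second argument. The Fourier transform is normalized by $f(x)=\int e^{ix\cdot\xi}\hat f(\xi)d\xi$. We put $\omega=(-\Delta)^{1/2}$, $\Box=\partial_t^2-\Delta$ and $L(t)=1+\ln t$. We fix smooth radial functions $\chi$ and $\eta$ such that $0\le\chi\le1$, $\chi=1$ for $|\xi|\le1$, $\chi=0$ for $|\xi|\ge2$, and such that $\eta\ge0$ is supported in the unit ball and has integral one. We let $\eta_h=h^{-3}\eta(\cdot/h)$. The constants in $\les$ do not depend on time. Unless otherwise stated they may depend on the solution, and $t\ge1$.

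For $\lambda>0$ we define the truncation $[v]_\lambda=v\min(1,\lambda/|v|)$. This map is $1$-Lipschitz on $\mathbb C$ and commutes with multiplication by phases. Therefore
\begin{equation}\label{trunc}
|\nabla_a[v]_\lambda|\le|\nabla_av| .
\end{equation}

\begin{lemma}\label{basic}
Let $1\le c\le\infty$ and let $(u,A)$ be a localized solution.

(1) The functions $|x|^2u$, $|x|\nabla u$ and $\la x\ra j$ belong to $L^\infty_{loc}(\R,L^2)$, and $k(t)+\|yv(t)\|_2\les1$.

(2) With constants depending only on upper bounds for $Q$, $H$ and $\||x|W(0)\|_2$,
\begin{gather}
|\hat W(t,\xi)|\le|\hat W(0,\xi)|+Ct,\qquad\|\omega^{-1}W(0)\|_2\les1,\label{W1}\\
\|\omega^{-1/4}W(t)\|_2\les t^{1/6},\qquad\|a(t)\|_2\les t^{1/6},\qquad\|a(t)\|_4\les t^{5/12}.\label{W2}
\end{gather}
\end{lemma}

\begin{proof}
\underline{Part (1).} Let $p=|x|^2/(1+\varepsilon|x|^2)$, so that $|\nabla p|\le2p^{1/2}$ and $|\Delta p|\le C$. Then
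\[
\partial_t\|pu\|_2\le2\|p^{1/2}\nabla_Au\|_2+C,\qquad\|p^{1/2}\nabla_Au\|_2^2\le\|pu\|_2\|\Delta_Au\|_2+C .
\]
Gronwall's lemma, the limit $\varepsilon\to0$ and the inclusion $H^2\subset L^\infty$ give the first statement. The second follows from $\partial_t\|xu\|_2\le\|\nabla_Au\|_2\le(2H)^{1/2}$.

\underline{Part (2).} The wave equation gives $\partial_t|\hat W|\le|\hat\jmath|$, and $\|j\|_1\le(2QH)^{1/2}$. Together with Hardy's inequality this proves \eqref{W1}. Using \eqref{W1} for $|\xi|\le t^{-2/3}$ and the energy for $|\xi|\ge t^{-2/3}$, we get $\|\omega^{-1}W\|_2\les t^{2/3}$. Then \eqref{W2} follows by interpolation with the energy, since $\|a\|_2=t^{-1/2}\|A\|_2$ and $\|a\|_4\les t^{1/4}\|\omega^{3/4}A\|_2$.
\end{proof}

The next lemma is the entropy estimate of \cite{X}. The vector potential does not affect it.

\begin{lemma}\label{entropy}
For a localized solution with $1\le c\le\infty$, and for $T\ge1$, $\lambda\ge2$,
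\[
\int_{|v(T)|>\lambda}n(T)\,dy\le\frac{C+S(T)}{2\ln\lambda-1}.
\]
\end{lemma}

\begin{proof}
Let $\beta(n)=(1+n)\ln(1+n)-n$. Then $0\le\beta(n)\le n^2$ and $\beta(n)\ge n(\ln n-1)$. By \eqref{cont},
\[
\partial_t\int\beta(n)=t^{-2}\int\frac{2\Re(\bar v\nabla_av)\cdot\Im(\bar v\nabla_av)}{1+n}\le k^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{symbol}
Let $\Omega$ be a ball and let $|\partial_y^\alpha p(y,\xi)|\le h(\xi)$ for $y\in\Omega$ and $|\alpha|\le2$. Then $I(y)=\int e^{ity\cdot\xi}p(y,\xi)d\xi$ satisfies
\[
\|I\|_{L^2(\Omega)}\le C_\Omega\,t^{-3/2}\|h\|_2,\qquad\|I\|_{L^4(\Omega)}\le C_\Omega\,t^{-3/4}\||\xi|^{3/4}h\|_2 .
\]
\end{lemma}

\begin{proof}
Let $I_z(x)=\int e^{ix\cdot\xi}p(z,\xi)d\xi$. For $r=2,4$, the Sobolev inequality in $z$ gives
\[
|I(y)|^r\le C_\Omega\sum_{|\alpha|\le2}\int_\Omega|\partial_z^\alpha I_z(ty)|^r\,dz .
\]
We integrate over $y$ and use Plancherel's theorem or the embedding $\dot H^{3/4}\subset L^4$.
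\end{proof}

For a function on $[0,\infty)\times\R^3$ we write $f\in\mathcal O_p$ if $|f(t,x)|\les\la t\ra^{-p}\big\la x/\la t\ra\big\ra^{-4}$.

\begin{lemma}\label{kirch}
(1) The function $\int_{|x-tz|\le1}\la z\ra^{-4}dz$ belongs to $\mathcal O_3$.

(2) Let $\Box\phi=f$ with zero data at $t=0$. If $f\in\mathcal O_2$, then $\|\phi(t)\|_\infty\les1$. If $f\in\mathcal O_3$, then $\|\phi(t)\|_\infty\les t^{-1}L(t)$.
\end{lemma}

\begin{proof}
\underline{Part (1).} The integral is at most $C\min(1,t^{-3})$. If $|x|\ge2\la t\ra$, then $|z|\ge|x|/2t$ in the domain of integration, and the integral is at most $Ct|x|^{-4}$.

\underline{Part (2).} The surface integral of $\la x\ra^{-4}$ over any sphere is bounded by an absolute constant. For $f\in\mathcal O_p$, Kirchhoff's formula therefore gives
\[
|\phi(t,x)|\les\int_0^t\la s\ra^{-p}\min\Big(t-s,\frac{\la s\ra^2}{t-s}\Big)ds\les t^{-1}\int_0^t\la s\ra^{2-p}ds .\qedhere
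\]
\end{proof}

\section{A priori estimates}

In this section $c=1$. We begin with an estimate which needs no localization. The multiplier is of the kind used by Lin and Strauss \cite{LS} and by Graf \cite{Gr}, with the transition from quadratic to linear growth completed at the light cone. We denote by $\nabla^\perp$ the part of the gradient orthogonal to $x$.

\begin{lemma}\label{mor}
For every finite energy solution there is a function $d\ge0$ with $\int_1^\infty d(t)\,dt/t\le C(Q+H)$ such that, for every $\theta<1$,
\begin{equation}\label{dlow}
\int_{|y|\le\theta}\big(|\nabla_{A+y}u|^2+e\big)dx+\int\la y\ra^{-1}\big|\nabla^\perp|u|\big|^2dx\le C_\theta\,d(t).
\end{equation}
Moreover $n(t)\,dy$ converges in $\mathcal D'(\ball)$ to a positive measure $\nu$.
\end{lemma}

\begin{proof}
For a smooth real function $f(y)$ let
\[
I_f(t)=\int\big(\nabla f\cdot(j+\Pi)+(f-y\cdot\nabla f)\rho\big)dx .
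\]
By \eqref{field}, \eqref{matter} and the conservation of charge,
\begin{equation}\label{If}
\begin{gathered}
t\,\partial_tI_f=d_f-\frac1{4t^2}\int(\Delta^2f)\rho\,dx,\\
d_f=\int\partial_l\partial_mf\,\Big(\Re\overline{(\nabla_{A+y}u)_l}(\nabla_{A+y}u)_m+\Sigma_{lm}-\Pi_ly_m\Big)dx .
\end{gathered}
\end{equation}
For the functions $f$ used below all the coefficients are bounded. Hence $|I_f|\le C(Q+H)$, and the integrated form of \eqref{If} extends from $H^2$ solutions to finite energy ones.

Take first $f=f(s)$ with $s=|y|$ and $f'(0)=0$, where $f''$ is smooth, nonincreasing, equal to $1$ near $0$, positive for $s<1$ and zero for $s\ge1$. Then $f'/s\ge f''$, and $f'/s$ is comparable to $\la s\ra^{-1}$. Write $e=e_r+e_\perp$, according to the radial and the angular components of $E$ and $B$. The radial components of $\Sigma$ and $\Pi$ satisfy $\Sigma_{rr}=e_\perp-e_r$ and $|\Pi_r|\le e_\perp$. The electromagnetic part of the integrand of $d_f$ is therefore
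\[
f''(e_\perp-e_r-s\Pi_r)+2(f'/s)e_r\ge f''(1-s)e_\perp+(f'/s)e_r .
\]
The Hessian of $f$ has radial eigenvalue $f''$ and angular eigenvalue $f'/s$, which controls the part containing $u$. Thus $d=d_f$ satisfies \eqref{dlow}, and \eqref{If} bounds $\int d\,dt/t$.

Take now $f\in C_0^\infty(\ball)$. Then $|d_f|\les d$, so that $I_f(t)$ has a limit. Furthermore
\[
\Big|I_f-\int fn\,dy\Big|\les d^{1/2}+d,\qquad\Big|\partial_t\int fn\,dy\Big|\les t^{-1}d^{1/2}.
\]
As $T\to\infty$, both the infimum of $d$ and the oscillation of $\int fn$ over $[T,2T]$ tend to zero. Hence $\int fn$ has the same limit as $I_f$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P4}]
If the statement is false, there are times $t_l\to\infty$ with $d(t_l)\to0$ and $\|u(t_l)\|_4>\varepsilon$. The functions $U_l=|u(t_l)|$ are bounded in $H^1$. Since $\|j\|_1$ is bounded, the conservation of charge gives
\[
\int\big(1-\chi(x/Rt_l)\big)U_l^2\,dx\le o(1)+C/R .
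\]
We can thus fix $R$ so that $\|U_l\|_{L^4(|x|<2Rt_l)}\ge\varepsilon/2$ for large $l$. Summing the Sobolev inequality over unit cubes, we find such cubes, with centers $|x_l|\le3Rt_l$, on which the $L^4$ norm of $U_l$ is bounded below. By Rellich's theorem a subsequence of $U_l(x_l+\cdot)$ has a nonzero weak limit $U\in H^1$.

If $|x_l|\le t_l/4$ along a subsequence, then $\nabla U=0$ by \eqref{dlow}. Otherwise $|x_l|\to\infty$, and we may assume that $x_l/|x_l|$ converges. By \eqref{dlow}, the derivatives of $U$ orthogonal to the limiting direction vanish. In both cases $U\in L^2$ implies $U=0$, a contradiction.
\end{proof}

We turn to the dilation identity. Let $(u,A)$ be localized. We have
\[
tk^2=t\|\nabla_Au\|_2^2-2\int x\cdot j+t^{-1}\int|x|^2\rho,\qquad tj\cdot E-x\cdot(\rho E+j\times B)=t\,\tilde j\cdot F .
\]
Therefore \eqref{matter} gives
\begin{equation}\label{id1}
\partial_t(tk^2)=-k^2+2t\int\tilde j\cdot F\,dx .
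\end{equation}
Next $2(e-y\cdot\Pi)=|F|^2+(y\cdot B)^2+(1-|y|^2)|B|^2$. Since $\Sigma$ has trace $e$, \eqref{field} gives
\begin{equation}\label{id2}
\partial_t\Big\{t\int\big(|F|^2+(y\cdot B)^2+(1-|y|^2)|B|^2\big)dx\Big\}=-2t\int\tilde j\cdot F\,dx .
\end{equation}
The identity \eqref{id2} holds for any Maxwell field with $E$, $\la x\ra B$, $j$ and $\la x\ra\rho$ in $L^\infty_{loc}(L^2)$. Indeed a cutoff $\chi(x/R)$ produces only an error $O(\int_{|x|>R}e)$.

The interaction terms cancel in the sum of \eqref{id1} and \eqref{id2}, and the only negative term which is differentiated is the contribution of $(1-|y|^2)|B|^2$ for $|y|>1$. To control it we subtract a reference field.

Let $\mu$ be real and measurable with $|\mu(z)|\les\la z\ra^{-6}$. For $t\ge0$ define
\[
(\rho^s,j^s)(t,x)=\int(1,z)\,\eta(x-tz)\,\mu(z)\,dz .
\]
This is a conserved current, and $J^s(t,y)\equiv t^3j^s(t,ty)=(\eta_{1/t}\star(y\mu))(y)$. Let
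\[
\Box U^s=\rho^s,\qquad\Box A^s=j^s,\qquad U^s(0)=(4\pi|x|)^{-1}\star\rho^s(0),
\]
the other three Cauchy data being zero. The function $\partial_tU^s+\nabla\cdot A^s$ is a free wave with zero data, and so it vanishes. Hence $E^s=-\partial_tA^s-\nabla U^s$ and $B^s=\nabla\times A^s$ solve the Maxwell equations with sources $(\rho^s,j^s)$. We define $F^s$ and $\tilde j^s$ in the same way as $F$ and $\tilde j$.

\begin{lemma}\label{ref}
One has $\|E^s\|_2+\|B^s\|_2\les1$ and $\|\la y\ra t\tilde j^s\|_2\les t^{-3/2}$. For every localized solution,
\begin{equation}\label{work}
\Big|\int_1^Tdt\ t\int\tilde j\cdot F^s\,dx\Big|\les1+S(T)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde\eta(x)=x\eta(x)$. By Lemma \ref{kirch}, both $j^s$ and $t\tilde j^s=-\int\tilde\eta(x-tz)\mu\,dz$ belong to $\mathcal O_3$. Together with the energy inequality this gives the first two bounds.

Let $\Lambda=t\partial_t+x\cdot\nabla$, so that $\Box\Lambda=(\Lambda+2)\Box$. Then
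\[
tF^s=-\nabla\Theta-Z,\qquad\Theta=tU^s-x\cdot A^s,\qquad Z=(\Lambda+1)A^s .
\]
Using $\partial_tU^s+\nabla\cdot A^s=0$ we compute
\begin{align*}
\Box Z&=\int z\,(\nabla\cdot\tilde\eta)(x-tz)\,\mu\,dz,\\
\Box\Theta&=\int(t-x\cdot z)\,\eta(x-tz)\,\mu\,dz,\\
\Box\Lambda\Theta&=\nabla\cdot\int(t-x\cdot z)\,\tilde\eta(x-tz)\,\mu\,dz+\int z\cdot\tilde\eta(x-tz)\,\mu\,dz .
\end{align*}
For $|x-tz|\le1$ we have $|t-x\cdot z|\les\la t\ra\la z\ra^2$. The two integrals containing that factor thus belong to $\mathcal O_2$, and the other two to $\mathcal O_3$.

The Cauchy data of $Z$ vanish. Those of $\Theta$ are $(0,U^s(0))$ with $|U^s(0)|\les|x|^{-1}$, and they generate a bounded free wave. Those of $\Lambda\Theta$ are $(0,(1+x\cdot\nabla)U^s(0))$. They are smooth, and compactly supported by Newton's theorem, so that they generate a free wave which is $O(t^{-1})$. Lemma \ref{kirch} now gives
\[
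\|\Theta\|_\infty\les1,\qquad\Lambda\Theta=\nabla\cdot\Xi_1+\Xi_2,\qquad\|\Xi_1\|_\infty\les1,\qquad\|\Xi_2\|_\infty+\|Z\|_\infty\les t^{-1}L .
\]
By the conservation of charge,
\[
t\int\tilde j\cdot F^s=-\partial_t\int\rho\,\Theta+t^{-1}\int\rho\,\Lambda\Theta-\int\tilde j\cdot Z .
\]
By \eqref{dia} the last two terms are $O(t^{-1}Lk+t^{-2}L)$. Integration over time and the Schwarz inequality yield \eqref{work}.
\end{proof}

We can now prove the main a priori estimate.

\begin{proposition}\label{main}
Let $(u,A)$ be localized and let $\mu$ be as above. Put $B'=B-B^s$, $F'=F-F^s$ and
\[
\Gamma(T)=\int_1^T\frac{dt}t\int_{|y|>1}|y|^2|J-J^s|^2dy .
\]
Then at every time $T\ge1$,
\begin{gather}
T\int(|y|^2-1)_+|B'|^2dx\le8\Gamma(T)+C,\label{m1}\\
Tk(T)^2+S(T)+T\int\big(|F'|^2+(1-|y|^2)_+|B'|^2\big)dx\le8\Gamma(T)+C\big(1+S(T)^{1/2}\big).\label{m2}
\end{gather}
\end{proposition}

\begin{proof}
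Let $A'$ solve $\Box A'=j-j^s$ with the same Cauchy data as $A$ at $t=0$. Since $\nabla\times Pj=\nabla\times j$, we have $B'=\nabla\times A'$, and therefore $|B'|^2\le2|\nabla A'|^2$. By Lemma \ref{basic} and the weighted energy inequality, $\la x\ra\nabla_{t,x}A'\in L^\infty_{loc}(L^2)$.

The weight $p=t^{-1}(|x|^2-t^2)_+$ satisfies, for $|x|>t$,
\[
\partial_tp+|\nabla p|=-(|y|-1)^2,\qquad p=(|y|-1)(|x|+t).
\]
Consequently
\begin{align*}
\partial_t\int p\,|\nabla_{t,x}A'|^2dx&\le\int_{|x|>t}\Big(-(|y|-1)^2|\nabla_{t,x}A'|^2+2p\,|j-j^s|\,|\partial_tA'|\Big)dx\\
&\le\int_{|x|>t}(|x|+t)^2|j-j^s|^2dx\le4\,\partial_t\Gamma .
\end{align*}
This proves \eqref{m1}.

We now apply \eqref{id2} to the field $(E-E^s,B')$ and add \eqref{id1}. We obtain
\begin{multline*}
\partial_t\Big\{tk^2+t\int\big(|F'|^2+(y\cdot B')^2+(1-|y|^2)|B'|^2\big)dx\Big\}+k^2\\
=2t\int\tilde j\cdot F^sdx+2t\int\tilde j^s\cdot F'dx .
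\end{multline*}
The last term is $O(t^{-3/2})$ by Lemma \ref{ref}, because $\|\la y\ra^{-1}F'\|_2\les1$. Integrating over time and using \eqref{work} and \eqref{m1}, we get \eqref{m2}.
\end{proof}

\section{Asymptotic states inside the light cone}

Let $(u,A)$ be a localized solution with $1\le c\le\infty$. Let $\Omega$ be the ball $|y|<R$, where $R\le\theta c$ and $\theta<1$. In the next two lemmas the constants depend only on $R$, $\theta$, the cutoff functions, and upper bounds for $Q$, $H$ and $\||x|W(0)\|_2$. In particular they are independent of $c$.

As in \cite{GV2,GV3}, we split the interaction by a time dependent frequency cutoff. Here, however, we have no bound which makes the high frequency part of $y\cdot A$ integrable in time. We remove that part by a normal form, in the sense of \cite{Sa}. This is possible because a charge slower than light does not resonate with the radiation. Let
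\[
\kappa=t^{-7/8},\quad\chi_t(\xi)=\chi(\xi/\kappa),\quad\sigma=c^2|\xi|^2-(y\cdot\xi)^2,\quad Y=y\cdot\big(\partial_t\hat A-i(y\cdot\xi)\hat A\big).
\]
The wave equation is equivalent, in the direction $y$, to
\begin{equation}\label{nf}
\partial_t\big(e^{ity\cdot\xi}Y\big)=e^{ity\cdot\xi}\,y\cdot\big(\widehat{Pj}-\sigma\hat A\big).
\end{equation}
For $|y|<c$ we define $\varphi=\varphi_S+\varphi_L$ by
\begin{gather}
\varphi_S=\int e^{ity\cdot\xi}(1-\chi_t)\,\sigma^{-1}Y\,d\xi,\label{phiS}\\
\partial_t\varphi_L=\int e^{ity\cdot\xi}\Big(\chi_t\big(|\xi|^{-2}\hat\rho-y\cdot\hat A\big)+(\partial_t\chi_t)\,\sigma^{-1}Y\Big)d\xi,\qquad\varphi_L(1)=0 .\label{phiL}
\end{gather}
For $c=\infty$ the terms containing $\sigma^{-1}$ are absent. Since $t^{-1}V(t,y)=g(u)(t,ty)-y\cdot A(t,ty)$, it follows from \eqref{nf} that the potential in \eqref{weq} is
\begin{equation}\label{rem}
\mathcal R\equiv t^{-1}V-\partial_t\varphi=\int e^{ity\cdot\xi}(1-\chi_t)\big(|\xi|^{-2}\hat\rho-\sigma^{-1}y\cdot\widehat{Pj}\big)d\xi .
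\end{equation}

\begin{lemma}\label{phase}
Let $b=a+\nabla\varphi$. Then, all norms being taken over $\Omega$,
\begin{gather}
\|\partial_y^\alpha\partial_t\varphi_L\|_\infty\le C_\alpha t^{-3/4+|\alpha|/8},\qquad\|\varphi_S\|_2\les t^{-1/16},\label{ph1}\\
\|\mathcal R\|_2\les t^{-17/16},\qquad\|b\|_4\les t^{5/12},\qquad\|\nabla\cdot b\|_2\les t^{1/2}.\label{ph2}
\end{gather}
\end{lemma}

\begin{proof}
On $\Omega$ we have $|\partial_y^\alpha\sigma^{-1}|\les|\xi|^{-2}$ and $|\partial_y^\alpha Y|\les|\hat W|$, while $\hat\rho$ and $\hat\jmath$ are bounded. Also $|\partial_t\chi_t|\les t^{-1}\le|\xi|$ on the support of $\partial_t\chi_t$. By \eqref{W1}, the integral in \eqref{phiL} is bounded by a multiple of
\[
\int_{|\xi|\le2\kappa}\big(|\xi|^{-2}+|\xi|^{-1}|\hat W|\big)d\xi\les\kappa+\kappa^{3/2}+t\kappa^2\les t^{-3/4}.
\]
Each derivative in $y$ costs a factor $t\kappa=t^{1/8}$. This proves the first estimate, and gives $|\nabla\varphi_L|\les t^{3/8}$ and $|\Delta\varphi_L|\les t^{1/2}$.

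In \eqref{phiS} we have $t|\xi|\ge1$, so that each derivative in $y$ costs a factor $t|\xi|$. Lemma \ref{symbol}, \eqref{W1} and \eqref{W2} yield
\begin{gather*}
\|\varphi_S\|_2\les t^{-3/2}(\kappa^{-1}+t\kappa^{-1/2})\les t^{-1/16},\qquad\|\mathcal R\|_2\les t^{-3/2}\kappa^{-1/2}=t^{-17/16},\\
\|\nabla\varphi_S\|_4\les t^{1/4}\|\omega^{-1/4}W\|_{L^2(\R^3)}\les t^{5/12},\qquad\|\Delta\varphi_S\|_2\les t^{1/2}\|W\|_{L^2(\R^3)} .
\end{gather*}
Since $\nabla\cdot a=0$ and $\|a\|_4\les t^{5/12}$, the lemma follows.
\end{proof}

Let $w=e^{i\varphi}v$. For $\psi\in C_0^\infty(\Omega)$, \eqref{weq} and \eqref{ph2} give
\[
|\partial_t\la\psi,w\ra|\les t^{-2}\|\Delta_b\psi\|_2+\|\mathcal R\psi\|_2\le C_\psi\,t^{-17/16}.
\]
Hence $w(t)$ has a weak limit $w_+$ in $L^2(|y|<c)$. Since $\varphi_S\to0$ in $L^2_{loc}$, the function $e^{i\varphi_L}v$ has the same weak limit. Together with Lemma \ref{mor} this proves Part (1) of Proposition \ref{P1}.

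In order to bound $w_+$ from below we need test functions as rough as the solution itself.

\begin{lemma}\label{persist}
Let $\zeta\in C_0^\infty(\Omega)$ with $0\le\zeta\le1$. Let $T\ge1$ and let $f\in H^1$ with $\|f\|_\infty\le T^{1/20}$. Put $N=T^{1/2}L(T)$ and
\[
\psi(t)=\exp\big(\tfrac i2(T^{-1}-t^{-1})\Delta\big)\,\chi(-i\nabla/N)f,\qquad T\le t\le\infty .
\]
Then $\|\psi(t)\|_2\le\|f\|_2$ and, for all $t\ge T$,
\begin{equation}\label{pers}
\big|\la\zeta\psi(t),e^{i(\varphi(t)-\varphi(T))}v(t)\ra-\la\zeta f,v(T)\ra\big|\les T^{-1/80}L(T)^5+N^{-1}\|\nabla f\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
In this proof $L=L(T)$. After a dilation by $N$, the multiplier which defines $\psi$ is $\chi(\xi)e^{-is|\xi|^2}$ with $0\le s\le L^2$. That function and its product with $\xi$ have $H^2$ norm $O(L^4)$, so that their kernels have $L^1$ norm $O(L^4)$. Thus
\[
\|\psi(t)\|_\infty+N^{-1}\|\nabla\psi(t)\|_\infty\les L^4T^{1/20}.
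\]
The function $w'=e^{i(\varphi(t)-\varphi(T))}v$ solves \eqref{weq} with potential $\mathcal R$ and with $b'=b-\nabla\varphi(T)$. For $t\ge T$, $b'$ satisfies the same bounds \eqref{ph2} as $b$. Since $i\partial_t\psi=-(2t^2)^{-1}\Delta\psi$,
\[
\partial_t\la\zeta\psi,w'\ra=i(2t^2)^{-1}\la\Delta_{b'}(\zeta\psi)-\zeta\Delta\psi,w'\ra-i\la\zeta\psi,\mathcal Rw'\ra,
\]
where
\[
\Delta_{b'}(\zeta\psi)-\zeta\Delta\psi=2\nabla\zeta\cdot\nabla\psi+(\Delta\zeta)\psi-2ib'\cdot\nabla(\zeta\psi)-\big(i\nabla\cdot b'+|b'|^2\big)\zeta\psi .
\]
Therefore
\[
|\partial_t\la\zeta\psi,w'\ra|\les L^5T^{1/20}\big(T^{1/2}t^{-19/12}+t^{-7/6}+t^{-17/16}\big).
\]
The integral of the right hand side over $[T,\infty)$ is $O(L^5T^{-1/80})$. Finally $\|\psi(T)-f\|_2\le N^{-1}\|\nabla f\|_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}, Part (2)]
Let $\zeta\in C_0^\infty(\ball)$ with $0\le\zeta\le1$. By Part (1),
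\[
\lim_{t\to\infty}\|\zeta(e^{i\varphi_L}v-w_+)\|_2^2=\int\zeta^2d\nu-\|\zeta w_+\|_2^2 .
\]
This gives the positivity, and it suffices to bound the right hand side by $80\gamma$. We may assume that $\gamma<\infty$.

Let $\gamma'>\gamma$ and choose $\mu\in C_0^\infty$ for which the lower limit in \eqref{gamma} is less than $\gamma'$. Since $\||y|(J^s-y\mu)\|_2\les t^{-1}$, there is a sequence of times $T\to\infty$ along which $\Gamma(T)\le\gamma'\ln T$. All limits below are taken along that sequence. By \eqref{m2},
\[
S(T)\le(8\gamma'+o(1))\ln T,\qquad Tk(T)^2\les L(T).
\]
Let $\lambda=T^{1/20}$ and $f=\zeta[v(T)]_\lambda$. Lemma \ref{entropy} gives
\begin{equation}\label{flow}
\|f\|_2^2\ge\int\zeta^2n(T)-\int_{|v(T)|>\lambda}n(T)\ge\int\zeta^2d\nu-80\gamma'-o(1).
\end{equation}
By \eqref{trunc} and \eqref{W2},
\[
\|\nabla f\|_2\les1+Tk(T)+\lambda T^{5/12}\les(TL(T))^{1/2}.
\]
Hence the right hand side of \eqref{pers} tends to zero. Moreover $\la\zeta f,v(T)\ra\ge\|f\|_2^2$. Letting $t\to\infty$ in \eqref{pers} for each fixed $T$, we obtain
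\[
\|f\|_2^2-o(1)\le|\la\zeta\psi(\infty),e^{-i\varphi(T)}w_+\ra|\le\tfrac12\|f\|_2^2+\tfrac12\|\zeta w_+\|_2^2 .
\]
Together with \eqref{flow} this gives $\|\zeta w_+\|_2^2\ge\int\zeta^2d\nu-80\gamma'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P3}]
By time reversal it suffices to consider $t\ge0$. The energies are bounded uniformly in $c$, so that $\|A_c\|_6\les c^{-1}$ and $\|u_c\|_3\les1$. The difference of the two Schr\"odinger equations gives
\[
\partial_t\|u_c-u_\infty\|_2\le\|A_c\|_6\|\nabla u_\infty\|_3+\|A_c\|_6^2\|u_\infty\|_6+\|g(u_c)-g(u_\infty)\|_6\|u_\infty\|_3 .
\]
By the Hardy-Littlewood-Sobolev inequality the last term is $O(\|u_c-u_\infty\|_2)$. Since $u_\infty\in C(\R,H^2)$, it follows that $u_c\to u_\infty$ in $L^2$ uniformly on bounded time intervals.

For $u_\infty$, the pseudoconformal law \cite{GV0} reads $\partial_t\{t(k^2+\|\nabla g(u_\infty)\|_2^2)\}=-k^2$. Thus $S(\infty)<\infty$ and $\|\nabla v_\infty(T)\|_2\les T^{1/2}$.

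Let $\varepsilon>0$. Since $\|yv_\infty\|_2$ is bounded, we can choose $R$ and $\zeta$ as in Lemma \ref{persist} such that $\int(1-\zeta^2)|v_\infty(t)|^2\le\varepsilon/2$ for all $t\ge1$. Let $f=\zeta[v_\infty(T)]_\lambda$ with $\lambda=T^{1/20}$, so that $\|\nabla f\|_2\les T^{1/2}$. We fix $T$ so large that the right hand side of \eqref{pers}, including its constant, is at most $\varepsilon$ for all $c\ge2R$, and that $\la\zeta f,v_\infty(T)\ra\ge Q-\varepsilon$. The latter is possible by Lemma \ref{entropy}.

For $c$ large enough, including $c=\infty$, we have $\Re\la\zeta f,v_c(T)\ra\ge Q-2\varepsilon$. We apply Lemma \ref{persist} to $v_c$, with its own phase $\varphi$ extended by zero to $|y|\ge c$. Since $\|\zeta\psi\|_2^2\le Q=\|v_c\|_2^2$, we obtain
\begin{equation}\label{close}
\|e^{i(\varphi(t)-\varphi(T))}v_c(t)-\zeta\psi(t)\|_2^2\le6\varepsilon\qquad\text{for all }t\ge T .
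\end{equation}
The function $\psi$ does not depend on $c$. Hence $\||v_c(t)|-|v_\infty(t)|\|_2\le2(6\varepsilon)^{1/2}$ for $t\ge T$, which proves \eqref{NR2}.

Let finally $h=e^{i\varphi(T)}\zeta\psi(\infty)$. By \eqref{close} and \eqref{ph1}, $\limsup_{t\to\infty}\|e^{i\varphi_c}v_c-h\|_2\le(6\varepsilon)^{1/2}$. Passing to the weak limit in $|y|<c$ gives $\|w_c-h\|_2\le(6\varepsilon)^{1/2}$. This proves \eqref{NR1}.
\end{proof}

\section{Asymptotic completeness}

This section contains the proof of Proposition \ref{P2}. We take $c=1$ and assume \eqref{ext}, that is $|v|\les\la y\ra^{-3}$ for $|y|\ge1$. We write $L=L(t)$. The assumption implies
\begin{equation}\label{Jext}
\int_{|y|>1}|y|^2|\tilde J|^2dy\les k^2,\qquad\int_{|y|>1}|y|^2|J|^2dy\les1 .
\end{equation}
Proposition \ref{main} with $\mu=0$ therefore gives the preliminary estimate
\begin{equation}\label{log}
k^2+\|F\|_2^2+\int\big|1-|y|^2\big|\,|B|^2dx\les t^{-1}L .
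\end{equation}

We now use the radial gauge of Cronstr\"om \cite{Cr}. In this section
\[
\varphi(t)=\int_1^ts^{-1}V(s)\,ds,\qquad w=e^{i\varphi}v,\qquad b=a+\nabla\varphi .
\]
The potential in \eqref{weq} vanishes, and
\[
\partial_tb(t,y)=\big((\Lambda+1)A+t\nabla g(u)-\nabla(x\cdot A)\big)(t,ty)=-tF(t,ty).
\]
By \eqref{log} we have $\|\partial_tb\|_2=t^{-1/2}\|F\|_2\les t^{-1}L^{1/2}$. Since $b(1)=A(1)\in L^2$,
\begin{equation}\label{bb}
\|b(t)\|_2\les L^{3/2},\qquad\|\nabla_bw\|_2=tk\les(tL)^{1/2}.
\end{equation}
At each time $w\in H^1\cap L^\infty$ and $\nabla\varphi\in L^2$. By Lemma \ref{basic}, $\partial_tw\in L^\infty_{loc}(L^2)$. Thus \eqref{weq} gives
\begin{equation}\label{weak}
\la\psi,i\partial_tw\ra=(2t^2)^{-1}\la\nabla_b\psi,\nabla_bw\ra\qquad\text{for }\psi\in H^1\cap L^\infty .
\end{equation}

We first remove the logarithm from the estimate of $k$.

\begin{lemma}\label{finite}
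One has $S(\infty)<\infty$ and $k(t)\les t^{-1/2}$.
\end{lemma}

\begin{proof}
We shall show that $n(t)$ converges outside the cone at a polynomial rate, and use its limit as $\mu$ in Proposition \ref{main}.

Let $\zeta=\min(1,(|y|-1)_+)$ and $f=\zeta w$. Then $\|f\|_\infty\les1$, and $\|\nabla f\|_2\les(tL)^{1/2}$ by \eqref{bb}. From \eqref{weak},
\[
2t^2\la\psi,i\partial_tf\ra=\la\nabla\psi,\nabla f\ra-\la\nabla\psi,(\nabla\zeta+ib\zeta)w\ra+\la(\nabla\zeta-ib\zeta)\psi,\nabla_bw\ra .
\]
Let $\tau_h$ be the translation by $h\in\R^3$. For $\psi=\tau_{\pm h}f$ the last two terms are $O(t^{1/2}L^2)$. The contributions of the first term cancel in
\[
\partial_t\la\tau_hf,f\ra=\la\tau_hf,\partial_tf\ra+\overline{\la\tau_{-h}f,\partial_tf\ra}.
\]
Hence $|\partial_t\la\tau_hf,f\ra|\les t^{-3/2}L^2$, uniformly in $h$. For $1\le T\le t$ it follows that
\[
\|\tau_hf(t)-f(t)\|_2^2\les|h|^2\,TL(T)+\int_T^ts^{-3/2}L(s)^2ds .
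\]
For $|h|\le1$ we take $T=\min(t,|h|^{-1})$, and the right hand side is $O(|h|^{1/3})$. Thus, uniformly in $t$,
\begin{equation}\label{modulus}
\|(\tau_h-1)(\zeta^2n(t))\|_1\les|h|^{1/6}.
\end{equation}

On the other hand, \eqref{cont} and \eqref{log} give $|\int\Psi\,(n(t')-n(t))|\les t^{-1/3}\|\nabla\Psi\|_\infty$ for $t'\ge t$ and for bounded Lipschitz $\Psi$. Regularizing with $\eta_r$ and using \eqref{modulus}, we find
\[
\|\zeta^2(n(t')-n(t))\|_1\les r^{1/6}+r^{-1}t^{-1/3}\les t^{-1/21}\qquad\text{for }r=t^{-2/7}.
\]
Let $n_e=n\,1_{|y|>1}$. The layer $1<|y|<1+2s$ carries a charge $O(s)$, and $\zeta\ge s$ for $|y|\ge1+s$ when $s\le1$. Inserting a cutoff at distance $s$ from the sphere, we get
\[
\|n_e(t')-n_e(t)\|_1\les s+s^{-2}t^{-1/21},\qquad\|(\tau_h-1)n_e(t)\|_1\les s+s^{-3}|h|^{1/6}.
\]
We optimize in $s$. Then $n_e(t)$ has a limit $\mu$ in $L^1$ with $0\le\mu\les\la y\ra^{-6}$, and for some $\delta>0$,
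\[
\|n_e(t)-\mu\|_1\les t^{-\delta},\qquad\|(\tau_h-1)\mu\|_1\les|h|^\delta .
\]
Since $\la y\ra^4(n_e+\mu)$ is bounded, these estimates imply
\[
\int|y|^4|n_e-\mu|^2dy+\int|y|^2|\eta_{1/t}\star(y\mu)-y\mu|^2dy\les t^{-\delta}+t^{-2}.
\]
Together with \eqref{Jext} and \eqref{log}, this shows that $\Gamma(\infty)<\infty$ for that choice of $\mu$. The lemma follows from \eqref{m2}.
\end{proof}

By \eqref{dia} we now have $\|u(t)\|_6\les t^{-1/2}$.

\begin{lemma}\label{conv}
The function $w(t)$ has a strong limit $w_\infty$ in $L^2(\R^3)$.
\end{lemma}

\begin{proof}
Let $T$ be large, $\lambda=T^{1/4}$ and $\psi=[w(T)]_\lambda$. By Lemmas \ref{entropy} and \ref{finite}, $\|\psi-w(T)\|_2^2\les(\ln T)^{-1}$. For $t\ge T$, \eqref{trunc} and \eqref{bb} give
\[
\|\nabla_{b(t)}\psi\|_2\le Tk(T)+\lambda\|b(t)-b(T)\|_2\les T^{1/2}+T^{1/4}L(t)^{3/2}.
\]
By \eqref{weak} and the Schwarz inequality in time, $|\la\psi,w(t)-w(T)\ra|\les(\int_T^\infty k^2)^{1/2}$. Since $\|w\|_2$ is constant,
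\[
\|w(t)-w(T)\|_2^2=2\Re\la w(T),w(T)-w(t)\ra\les(\ln T)^{-1/2}+\Big(\int_T^\infty k^2\Big)^{1/2},
\]
which tends to zero as $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
\underline{Part (1).} It remains to identify the phase. Define $J_+$, $a_+$ and $V_+$ from the density $n_+=|w_\infty|^2$. For the moment $V_+$ is only a distribution. From \eqref{cont}, Lemma \ref{finite} and the boundedness of $\|yv\|_2$, we get
\[
|\hat n(t,\xi)-\hat n_+(\xi)|\les|\xi|\,t^{-1/2},\qquad|\hat J(t,\xi)-\hat J_+(\xi)|\les\la\xi\ra\,t^{-1/2}.
\]
The second estimate holds trivially also for $0<t<1$. Duhamel's formula for $A$ takes the form
\[
\hat a(t,\xi)=\hat a_f(t,\xi)+\int_0^1\frac{\sin((1-s)|\xi|)}{|\xi|}\,\widehat{PJ}(st,s\xi)\,ds,
\]
where $a_f$ is the rescaled free wave with the data of $A$. By \eqref{W1}, $\|a_f\|_2\les t^{-1/2}$. The difference between the last integral and \eqref{aplus} is $O(t^{-1/2})$ uniformly in $\xi$, and the Fourier transform of $g(v)-g(w_\infty)$ is $O(|\xi|^{-1}t^{-1/2})$. Hence for every $\zeta\in C_0^\infty(\R^3)$,
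\[
\|\zeta(V(t)-V_+)\|_{H^{-2}}\les t^{-1/2}.
\]

Let $\Phi(t',t)=\zeta(\varphi(t')-\varphi(t))$ for $t\le t'\le2t$. By \eqref{W2} and \eqref{bb}, both $\|\zeta V\|_2$ and $\|\nabla\varphi\|_2=\|b-a\|_2$ are $O(t^{1/6})$. Therefore
\[
\|\Phi(t',t)-\ln(t'/t)\,\zeta V_+\|_{H^{-2}}\les t^{-1/2},\qquad\|\Phi(t',t)\|_{H^1}\les t^{1/6}.
\]
The inequality $\|f\|_2\le\|f\|_{H^{-2}}^{1/3}\|f\|_{H^1}^{2/3}$ now gives
\[
\|\Phi(4t,2t)-\Phi(2t,t)\|_2+\|\Phi(t',t)-\log_2(t'/t)\,\Phi(2t,t)\|_2\les t^{-1/18}.
\]
Summing the first bound over dyadic times, we see that $\zeta V_+\in L^2$ and that $\|\Phi(2t,t)-(\ln2)\zeta V_+\|_2\les t^{-1/18}$. The second bound then gives
\[
\|\Phi(t',t)-\ln(t'/t)\,\zeta V_+\|_2\les t^{-1/18}.
\]
Summing once more, we conclude that $\varphi(t)-(\ln t)V_+$ has a limit $\varphi_+$ in $L^2_{loc}$. By Lemma \ref{conv} and dominated convergence, $e^{i(\ln t)V_+}v(t)$ tends in $L^2$ to $w_+=e^{-i\varphi_+}w_\infty$. Since $|w_+|=|w_\infty|$, this is \eqref{AC}.

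\medskip
\underline{Part (2).} The function $G(t)=e^{-it\omega}(\partial_tA+i\omega A)$ is bounded in $L^2$ and satisfies $\partial_tG=e^{-it\omega}P(\tilde j+y\rho)$. It suffices to prove that $\hat G(t)$ converges in $L^2(|\xi|<R)$ for every $R$.

The $L^6$ estimate and \eqref{ext} give $\|\la y\ra u\|_4\les t^{-3/8}$, so that
\[
\|\tilde j\|_{4/3}+\|\nabla_x(y\rho)\|_{4/3}\les(k+t^{-1})\|\la y\ra u\|_4\les t^{-7/8}.
\]
We use the Strichartz inequality \cite{St} in the dual form
\[
\Big\|\omega^{-1/2}\int e^{-it\omega}f(t)\,dt\Big\|_2\le C\|f\|_{L^{4/3}(\R^{3+1})}.
\]
For $t\ge T$ and $0<r\le1\le R$ it yields
\begin{equation}\label{ann}
\|\hat G(t)-\hat G(T)\|_{L^2(r/2<|\xi|<R)}\les(R^{1/2}+r^{-1/2})\,T^{-1/8}.
\end{equation}

It remains to control the low frequencies. We have $|\hat G|\le|\hat E|+|\hat B|$. At time $T$, let $K$ be the shell $||x|-T|<r^{-1/2}$. Since $E=F-y\times B$, $T|1-|y|^2|\ge||x|-T|$ and $|y|^2\le1+|1-|y|^2|$, the estimate \eqref{log} gives
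\[
\int_{\R^3\setminus K}e\,dx\les(r^{1/2}+T^{-1})L(T).
\]
The kernel of $\chi(-i\nabla/r)$ has bounded $L^1$ norm, and the integral of its modulus over any sphere is $O(r)$. By Schur's test, $\chi(-i\nabla/r)1_K$ has norm $O(r^{1/4})$ on $L^2$. Hence
\begin{equation}\label{low}
\|\hat G(T)\|_{L^2(|\xi|<r)}\les(r^{1/4}+T^{-1/2})L(T)^{1/2}.
\end{equation}
For $t^{-1/8}\le r\le1$ we apply \eqref{ann} and \eqref{low} with $T=r^{-8}$, and get $\|\hat G(t)\|_{L^2(r/2<|\xi|<r)}\les r^{1/5}$. The norm of $\hat G(t)$ over $|\xi|<t^{-1/8}$ tends to zero by \eqref{low} with $T=t$. Summing over dyadic shells, we obtain
\[
\limsup_{t\to\infty}\|\hat G(t)\|_{L^2(|\xi|<r)}\les r^{1/5}.
\]
Together with \eqref{ann}, this shows that $\hat G(t)$ is Cauchy in $L^2(|\xi|<R)$.
\end{proof}

\end{document}
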